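\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sEnd}{{\mathcal E}nd}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\gy}{{\rm gy}}

\begin{document}

\title{The section conjecture for flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $X$ is a hyperbolic curve over a number field $K$, a rational point of $X$ splits the homomorphism $\pi_1(X)\to{\rm Gal}(\bar K/K)$, and Grothendieck's section conjecture predicts that, cusps aside, there are no other splittings. If $X\to S$ is a morphism of smooth varieties over an algebraically closed field of characteristic $0$, one can ask the same question for the Tannaka groups $G(X)\to G(S)$ of all flat connections, regular singular or not.

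We show that the answer is positive when $S$ is affine of dimension at least $3$ and $X\to S$ is a tower of elementary fibrations, each of which is finite over a relative affine line. More generally, for $Y$ smooth, affine and dominant over $S$, every homomorphism $G(Y)\to G(X)$ over $G(S)$, open or not, comes from a unique $S$-morphism. For an arbitrary smooth affine $X$, we show that $X\to S$ has a section if and only if $G(X)\to G(S)$ has one. The proof rests on the Tannaka description of the Gau{\ss}-Manin connection.
\end{abstract}
\maketitle

\section{Introduction}

If $X$ is a smooth connected variety over an algebraically closed field $k$ of characteristic $0$, the bundles with a flat connection on $X$ form a Tannaka category $\sC(X)$. No condition is imposed at infinity. A base point identifies $\sC(X)$ with the category of representations of an affine group scheme $G(X)$. For a pointed variety $X_K$ over a function field $K\supset k$, Esnault and Hai \cite[Theorem 5.11]{EH} obtain an exact sequence
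\begin{equation}\label{1.1}
G(X_K/K)\to G(X_K/k)\to G(K/k)\to 0
\end{equation}
of groupoid schemes, and describe the Gau{\ss}-Manin connection by means of it. This is the de Rham counterpart of the sequence to which Grothendieck's section conjecture \cite{Gr} refers. In \cite{EH2} they restate that conjecture in terms of fiber functors on finite connections, and ask when a fiber functor over a scheme $S$ forces the existence of an $S$-point. We study the analogous question for the category of all connections.

Let $p:X\to S$ and $q:Y\to S$ be morphisms of smooth connected affine varieties. A {\it tensor functor over $S$} is a tensor functor $F:\sC(X)\to\sC(Y)$ together with a tensor isomorphism $Fp^*\cong q^*$. We denote the set of their isomorphism classes by $\Hom_{G(S)}(G(Y),G(X))$. If base points are chosen over a common point of $S$, and $G(X)\to G(S)$ is surjective, this is the set of homomorphisms $G(Y)\to G(X)$ over $G(S)$ up to conjugation by the kernel of $G(X)\to G(S)$. This follows from Tannaka duality and the triviality of torsors over $k$ \cite{Wi}. One has a map
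\begin{equation}\label{1.2}
\Hom_S(Y,X)\to \Hom_{G(S)}(G(Y),G(X)),\qquad u\mapsto u^*.
\end{equation}
For $Y=S$ it is the map
\begin{equation}\label{1.3}
X(S)\to\{\text{sections of }G(X)\to G(S)\}/\text{conjugation}.
\end{equation}

Assume that $\dim S\ge 3$ and that $q$ is dominant. Our main result (Theorem \ref{thm:main}) is that {\it the maps \eqref{1.2} and \eqref{1.3} are bijective if $X\to S$ is a tower of affine curves.} Here an affine curve is an elementary fibration which is finite over a relative affine line (Definition \ref{defn:curve}). Every affine curve over $k(S)$ spreads out to one over a dense open subset of $S$. The curves need not be hyperbolic, the family may be constant, and the homomorphisms need not be open. For instance, each section of $G(\A^{n+m})\to G(\A^n)$, $n\ge3$, is given by $m$ polynomials in $n$ variables.

For an arbitrary smooth affine $X$ we show (Theorem \ref{thm:ret}) that \eqref{1.2} has a canonical retraction. In particular (Corollary \ref{cor:split}),
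\begin{equation}\label{1.4}
X\to S\ \text{has a section}\iff G(X)\to G(S)\ \text{has a section}.
\end{equation}

In the \'etale theory, open homomorphisms to the fundamental group of a hyperbolic curve over a sub-$p$-adic field are geometric by Mochizuki's theorem \cite{Mo}; see \cite{Ca} for towers of curves. Sections are not open, and results on them concern particular curves, such as the generic ones \cite{Ha}, \cite{LW}. Topological and Hodge theoretic variants over $\C$ are studied in \cite{Xu}. For connections, earlier work deals with the homotopy sequence \cite{Zh}, \cite{dS}, its unipotent part \cite{La}, and the cohomology of $G(X)$ \cite{BHT}. We know of no earlier surjectivity result for \eqref{1.3}. Our proof uses irregular singularities in an essential way. That wild ramification should make affine varieties strongly anabelian in characteristic $p$ was suggested by Achinger \cite{Ac}.

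The proof has two steps. A tensor functor acts on $H^1$, and on the part of $H^2$ which comes from the Tannaka group. By the universal extension of \cite[Theorem 4.2]{EH}, this part contains certain Gysin classes of divisors, twisted by exponentials. The generic vanishing theorem for the Fourier transform, in the spirit of Katz and Laumon \cite{KL}, shows that for a general twist $F$ carries those classes to Gysin classes again. In the first step (Section 4) we conclude that the action of $F$ on the connections $d+dg$ commutes with restriction to divisors of $S$, and then that it comes from a ring homomorphism $u^*$. In the second step (Section 5) we apply $F$ to the universal extension of an arbitrary connection $V$. Generic vanishing converts the resulting extension into a morphism $u^*V\to FV$, and we build a tensor isomorphism out of those morphisms.

In Section 6 we deduce that the rational points of an affine curve $X_K$ are exactly the sections of \eqref{1.1} with good reduction, if $K$ has transcendence degree $\ge3$. We do not classify the other sections of \eqref{1.1}. We also show that both theorems fail for $\dim S=1$. The case $\dim S=2$ remains open.

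\section{The exponential connections and the Gau{\ss} classes}

From now on a {\it variety} is a smooth connected affine scheme of finite type over $k$, and tensor functors are exact, $k$-linear and symmetric. A function and its pull-backs are denoted by the same letter. A statement holds for a {\it general} element of a finite dimensional vector space if it holds on a dense Zariski open subset. We fix $i=\sqrt{-1}$ and $\sqrt2$ in $k$.

For a variety $Z$ and $V\in\sC(Z)$, we write $H^j(Z,V)$ for de Rham cohomology. By \cite[Proposition 2.2]{EH} the natural map
\begin{equation}\label{2.1}
\Ext^j_{\sC(Z)}(\sO,V)\to H^j(Z,V)
\end{equation}
is bijective for $j\le1$ and injective for $j=2$. We denote its image in degree $2$ by $T^2(Z,V)$. It contains the cup products of classes of degree $1$. Thus a tensor functor $F:\sC(Z)\to\sC(Z')$ induces maps
\begin{equation}\label{2.2}
F:H^1(Z,V)\to H^1(Z',FV),\qquad F:T^2(Z,V)\to T^2(Z',FV).
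\end{equation}
They are natural in $V$ and respect cup products. If $F$ is the pull-back along a morphism, they are the usual pull-back maps.

\begin{defn}
For $g\in\sO(Z)$ we set $E(g)=(\sO_Z,d+dg)$, so that $E(g)\otimes E(g')=E(g+g')$. For $h,a,v\in\sO(Z)$ we define the {\it Gau{\ss} classes}
$$\alpha(h)=[dh]\in H^1(Z,E(h^2)),\qquad \gamma(a,v)=[da\wedge dv]\in H^2(Z,E(av)).$$
\end{defn}

For a smooth divisor $D\subset Z$ and $U\in \sC(Z)$, the residue along $D$ yields the Gysin sequence
\begin{equation}\label{2.3}
H^{j+1}(Z\setminus D,U)\to H^j(D,U)\xrightarrow{\gy}H^{j+2}(Z,U)\to H^{j+2}(Z\setminus D,U).
\end{equation}
The map $\gy$ is natural in $U$, and $\gy(\beta|_D\cup e)=\pm\beta\cup\gy(e)$ for a class $\beta$ on $Z$. We call $v\in\sO(Z)$ a {\it smooth equation} if $dv$ vanishes at no zero of $v$. On $D=\{v=0\}$ one has $E(av)|_D=(\sO_D,d)$ for all $a$.

\begin{lem}\label{lem:basic}
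\begin{itemize}
\item[(i)] $H^0(Z,E(g))\ne0$ if and only if $g$ is constant.
\item[(ii)] If $h$ is not constant, then $\alpha(h)\ne0$.
\item[(iii)] One has $\gamma(h_1+ih_2,h_1-ih_2)=-2i\,\alpha(h_1)\cup\alpha(h_2)$. In particular all classes $\gamma(a,v)$ lie in $T^2$.
\item[(iv)] If $v$ is a smooth equation, then $\gamma(a,v)=\gy(1)$.
\end{itemize}
\end{lem}
\begin{proof}
A nonzero flat section $e$ of $E(g)$ gives $dg=-de/e$. So $dg$ has at most simple poles on a smooth compactification, and $g$ has no pole. This shows (i).

Suppose that $dh=d\varphi+2h\varphi\,dh$ with $\varphi\in\sO(Z)$. Then $\varphi$ is algebraic over $k(h)$. Taking the trace, we find a solution of $\varphi'+2h\varphi=1$ in $k(h)$. It can have no finite pole, and it cannot be a polynomial for degree reasons. This shows (ii).

The identity (iii) holds for the differential forms. Finally $dv/v$ has residue $1$, and $(d+d(av))(dv/v)=da\wedge dv$. This shows (iv).
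\end{proof}

We fix a variety $S$ of dimension $n$, and a finite dimensional subspace $P\subset\sO(S)$ which contains $1$ and generates $\sO(S)$ as an algebra. The following form of generic vanishing is proved in the Appendix.

\begin{prop}\label{prop:gv}
Let $Z$ be a variety, $Z\to S$ a smooth morphism, and $U\in\sC(Z)$. Let $T$ be the set of common zeros of $w_1,\dots,w_m\in\sO(Z)$. Then for general $(a_1,\dots,a_m)\in P^m$ one has
$$H^j\big(Z\setminus T,\,U\otimes E(a_1w_1+\dots+a_mw_m)\big)=0\quad\text{for } j<n.$$
\end{prop}

\begin{cor}\label{cor:gv}
Let $Z\to S$ and $U$ be as in Proposition \ref{prop:gv}, and let $n\ge3$.
\begin{itemize}
\item[(i)] Let $v\in\sO(Z)$ be a smooth equation with zero set $D$. For general $a\in P$, the map $\gy:H^j(D,U)\to H^{j+2}(Z,U\otimes E(av))$ is bijective for $j=0$ and injective for $j=1$.
\item[(ii)] Let $z\in\sO(Z)$. For general $h\in P$ one has
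$$H^1\big(Z,U\otimes E((h+z)^2)\big)\cong H^0(Z,U).$$
\end{itemize}
\end{cor}
\begin{proof}
Assertion (i) follows from \eqref{2.3}. We apply it to $Z\times\A^1$, to the coordinate $v$ of $\A^1$, to the connection $U\otimes E(2vz-v^2)$, and to $a=2h$. With the new coordinate $v'=v-h-z$ it gives
$$H^0(Z,U)\cong H^2\big(Z\times\A^1,\,U\otimes E((h+z)^2-v'^2)\big).$$
The cohomology of $E(-v'^2)$ on $\A^1$ has dimension $1$ and lies in degree $1$. So (ii) follows from the K\"unneth formula.
\end{proof}

\section{The Gau{\ss}-Manin connection of an exponential twist}

In this section we use the functors $f^*,f_*,f_!,f^!$ on holonomic complexes. They are normalized as for sheaves, a connection being placed in degree $0$. See the Appendix.

\begin{defn}\label{defn:curve}
A morphism of varieties $f:X\to B$ is an {\it affine curve} if the following conditions hold.
\begin{itemize}
\item[(i)] One has $X=\bar X\setminus\infty$, where $\bar X\to B$ is smooth and projective with connected fibers of dimension $1$, and $\infty$ is a nonempty divisor which is finite \'etale over $B$.
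\item[(ii)] Some $x\in\sO(X)$ has a pole of exact order $e\ge1$. By this we mean that $x$ generates $\sO_{\bar X}(e\infty)$ at every point of $\infty$.
\end{itemize}
A {\it tower of affine curves} is a composite of finitely many affine curves.
\end{defn}

Condition (i) says that $f$ is an elementary fibration in Artin's sense. Condition (ii) yields a finite morphism $X\to\A^1_B$. Given (i), it holds locally on $B$.

\begin{defn}
Let $f:X\to B$ be an affine curve. A connection $V\in\sC(X)$ is {\it good} if $f_!V\to f_*V$ is an isomorphism, and $f_*V=M(V)[-1]$ with $M(V)\in\sC(B)$. We then denote by
$$\xi(V)\in\Ext^1_{\sC(X)}(f^*M(V),V)$$
the adjunction map $f^*f_*V\to V$.
\end{defn}

Thus $M(V)$ is the Gau{\ss}-Manin connection on the first relative de Rham cohomology, and $\xi(V)$ is the analog over $B$ of the universal extension of \cite[Theorem 4.2]{EH}. It is functorial in $V$. Good connections are stable under extensions and under tensor product with $f^*N$, $N\in\sC(B)$. By the projection formula one has
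\begin{equation}\label{3.1}
M(V\otimes f^*N)=M(V)\otimes N,\qquad \xi(V\otimes f^*N)=\xi(V)\otimes1.
\end{equation}
If $V$ and its pull-back to $X\times_BB'$ are both good, then $M(V)$ and $\xi(V)$ commute with the base change $B'\to B$, because $f_!$ does.

A sufficiently irregular twist makes any connection good. This is a familiar device in the theory of wild ramification.

\begin{lem}\label{lem:good}
For $V\in\sC(X)$ there is an $N_0$ such that $V\otimes E(g)$ is good whenever $g$ has a pole of exact order $N\ge N_0$. For $V=\sO$ one can take $N_0=1$.
\end{lem}
\begin{proof}
Let $\jmath:X\to\bar X$ be the inclusion. We choose a coherent extension $V_0\subset\jmath_*V$ of the bundle $V$, and set $V_r=V_0(r\infty)$ for $r\in\Z$. There is an $m\ge1$ such that the relative connection $\nabla$ maps $V_r$ to $V_{r+m}\otimes\Omega^1_{\bar X/B}$ for all $r$. For $V=\sO$ we take $m=1$. If $N\ge m$, then $\nabla+dg$ induces the maps
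\begin{equation}\label{3.2}
V_r/V_{r-1}\to (V_{r+N+1}/V_{r+N})\otimes\Omega^1_{\bar X/B}
\end{equation}
given by multiplication with $dg$. They are bijective. Hence the relative de Rham complex of $\jmath_*(V\otimes E(g))$ is quasi-isomorphic to $V_0\to V_{N+1}\otimes\Omega^1_{\bar X/B}$. So the relative de Rham cohomology is coherent, and is thus an object of $\sC(B)$. A relatively flat section lies in all $V_r$, so it is zero. As $f$ is affine, only degree $1$ remains.

By \eqref{3.2}, each $V_r$ generates the $\sD_{\bar X}$-module $\jmath_*(V\otimes E(g))$. In a quotient supported on $\infty$, the image of $V_r$ is zero for $r\ll0$. So there is no such nonzero quotient, and $\jmath_!(V\otimes E(g))\to\jmath_*(V\otimes E(g))$ is surjective. For $N$ large the same holds for $V^\vee\otimes E(-g)$. By duality the map is then injective as well.
\end{proof}

\begin{prop}\label{prop:xi}
Let $V$ be good.
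\begin{itemize}
\item[(i)] Every class in $H^2(X,V)$ is a Yoneda product $\xi(V)\circ f^*\beta$ with $\beta\in H^1(B,M(V))$. In particular $T^2(X,V)=H^2(X,V)$.
\item[(ii)] Let $s$ be a section of $f$ with image $\Sigma$, and let $W\in\sC(B)$. There is an isomorphism
$$\Ext^1(M(V),W)\cong H^2(X,V^\vee\otimes f^*W)$$
which identifies the map $\Hom(s^*V,W)\to\Ext^1(M(V),W)$, $\psi\mapsto\psi\circ s^*\xi(V)$, with the Gysin map of $\Sigma$.
\end{itemize}
\end{prop}
\begin{proof}
Assertion (i) is the adjunction $\Hom(\sO_X,V[2])=\Hom(\sO_B,f_*V[2])$. For (ii) we use $f^!W=f^*W[2]$ and obtain
$$\Ext^1(M(V),W)=\Hom(f_*V,W)=\Hom(f_!V,W)=\Hom(V,f^!W).$$
The map $s^*\xi(V):f_*V\to s^*V$ is obtained by applying $f_*$ to $V\to s_*s^*V$. Since $f_!V=f_*V$, it is also obtained by applying $f_!$. Thus $\psi\circ s^*\xi(V)$ is adjoint to
$$V\to s_*s^*V\xrightarrow{\psi}s_*W=s_!s^!f^!W\to f^!W.$$
This composite is the Gysin image of $\psi$.
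\end{proof}

\section{The morphism attached to a tensor functor}

In this section $S$ has dimension $n\ge3$, the morphism of varieties $p:X\to S$ is arbitrary, and $F:\sC(X)\to\sC(Y)$ is a tensor functor over $S$. We identify $Fp^*$ with $q^*$. Up to Theorem \ref{thm:ret} we assume that $q:Y\to S$ is smooth.

Let $v\in\sO(S)$ be a smooth equation, and let $D$ be its zero set in $Y$. Then $D$ is smooth, and each of its components has an image of dimension $n-1$ in $S$. So a general $h\in P$ is constant on no component of $D$.

\begin{lem}[Key Lemma]\label{lem:key}
Assume that $D$ is not empty. Let $h\in\sO(S)$ be constant on no component of $D$, and let $b\in\sO(X)$. Then $F\alpha(h+vb)\ne0$, and the restriction of $F\big(E(2hvb+v^2b^2)\big)$ to $D$ is trivial.
\end{lem}
\begin{proof}
We first regard $a,v,h,b$ as the coordinates of $\A^4$. We set
$$h'=h+vb,\qquad a'=a-2hb-vb^2,\qquad Q=av+h^2=a'v+h'^2.$$
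Let
\begin{equation}\label{4.1}
0\to E(Q)\to W\to E(av)\oplus E(a'v)\to0
\end{equation}
be the extension with class $(\alpha(h),-\alpha(h'))$. On the hyperplane $v=0$ one has $h=h'$, so the flat section $(1,1)$ of the quotient lifts to $W$ there. Let $\tau\in H^2(\A^4,W)$ be the Gysin image of a lifting. By Lemma \ref{lem:basic} (iv), it maps to $(\gamma(a,v),\gamma(a',v))$.

For a general linear projection $\A^4\to\A^3$, the polynomials $Q$, $av$, $a'v$ have positive degree and constant leading coefficient along the fibers. By Lemma \ref{lem:good}, $W$ is good for this projection. So $\tau\in T^2(\A^4,W)$ by Proposition \ref{prop:xi} (i).

Now let $a\in P$. We pull back \eqref{4.1} and $\tau$ along $(a,v,h,b):X\to\A^4$, and apply $F$. The classes $\alpha(h)$ and $\gamma(a,v)$ come from $S$, so $F$ preserves them. Hence the pair $(\gamma(a,v),F\gamma(a',v))$ lifts to the class $F\tau\in H^2(Y,FW)$. It is therefore killed by the connecting homomorphism, which is to say
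\begin{equation}\label{4.2}
\alpha(h)\cup\gamma(a,v)=F\alpha(h')\cup F\gamma(a',v)\quad\text{in } H^3\big(Y,E(h^2)\otimes E(av)\big).
\end{equation}

The rank one connection $U=F\big(E(-2hvb-v^2b^2)\big)$ does not depend on $a$, and $F(E(a'v))=U\otimes E(av)$. We choose $a$ so that Corollary \ref{cor:gv} (i) holds for $U$ and for $E(h^2)$. Then $F\gamma(a',v)=\gy(e)$ for some $e\in H^0(D,U)$. Both sides of \eqref{4.2} are now Gysin images, and injectivity gives
$$\alpha(h)|_D=F\alpha(h')|_D\cup e\quad\text{in } H^1(D,E(h^2)).$$
By Lemma \ref{lem:basic} (ii) the left side is nonzero on each component of $D$. So $F\alpha(h')\neq0$, and $e$ trivializes $U|_D$.
\end{proof}

\begin{cor}\label{cor:local}
For every smooth equation $v\in\sO(S)$ and every $b\in\sO(X)$, the connection $F(E(vb))$ is trivial on $D$.
\end{cor}
\begin{proof}
We apply Lemma \ref{lem:key} to $(h+1,b/2)$ and to $(h,b/2)$, and take the quotient of the two connections.
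\end{proof}

\begin{lem}\label{lem:exact}
There is a $t\in P$ such that $t$ and $1-t$ are smooth equations with nonempty zero sets in $Y$, and such that any rank one connection on $Y$ which is trivial on one of those two sets is isomorphic to $E(g)$ for some $g\in\sO(Y)$.
\end{lem}
\begin{proof}
We descend $q$ and $P$ to a countable algebraically closed field $k_0$, and embed $k_0$ in $\C$. By Bertini's theorem in the form \cite[Theorem 1.1]{FL}, the zero set $D\subset Y$ of a general element of $P$ is smooth and irreducible, and $\pi_1(D(\C))\to\pi_1(Y(\C))$ is surjective. We choose $t$ over $k_0$ such that $t$ and $1-t$ are smooth equations with this property. A connection $L$ with a trivialization on $D$ is defined over a countable algebraically closed extension of $k_0$, which embeds in $\C$ over $k_0$. An isomorphism $L\cong E(g)$ over $\C$ specializes to one over this field. So we may assume $k=\C$.

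Let $\bar Y$ be a smooth projective compactification with normal crossings boundary. We use the degeneration of the logarithmic Hodge spectral sequence and the strictness of the Hodge filtration \cite[2.3.5 and 3.2.13]{De}. As $L$ is flat, $c_1(L)=0$ in $H^2(Y,\C)$. Hence the Atiyah class of an extension of the line bundle to $\bar Y$ vanishes in $H^1(\bar Y,\Omega^1_{\bar Y}(\log))$, and this extension has a logarithmic connection. Its curvature is a logarithmic $2$-form with trivial class, so it is zero. Thus $L=L'\otimes(\sO,d+\omega)$, with $L'$ regular singular and $\omega$ closed.

Since $L|_D$ is trivial, $\omega|_D$ is logarithmic. The restriction $H^1(Y,\C)\to H^1(D,\C)$ is injective and strict. So the class of $\omega$ is the class of a logarithmic form, that is $\omega-dg$ is logarithmic for some $g\in\sO(Y)$. Now $L\otimes E(-g)$ is regular singular and has the same monodromy as $L$. This monodromy is trivial on $\pi_1(D(\C))$, hence trivial. Thus $L\cong E(g)$.
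\end{proof}

We fix such a $t$. Writing $b=tb+(1-t)b$, we see from Corollary \ref{cor:local} that $F(E(b))\cong E(\ell(b))$ for a function $\ell(b)$. By Lemma \ref{lem:basic} (i), this defines an additive map
\begin{equation}\label{4.3}
\ell:\sO(X)\to\sO(Y)/k.
\end{equation}

\begin{prop}\label{prop:ring}
The map $\ell$ lifts to a homomorphism of $\sO(S)$-algebras $\phi:\sO(X)\to\sO(Y)$.
\end{prop}
\begin{proof}
We fix $b\in\sO(X)$ and a representative $\ell_0$ of $\ell(b)$. For $v\in\sO(S)$ we set
$$\mu(v)=d\big(\ell(vb)-v\ell_0\big).$$
This is a closed form on $Y$, additive in $v$. Let $v$ be nonconstant. For all but finitely many $c\in\Z$, the function $v-c$ is a smooth equation with a nonempty zero set in $Y$. By Corollary \ref{cor:local}, $\ell((v-c)b)=\ell(vb)-c\ell_0$ is locally constant on this set. So $\mu(v)\wedge dv$ vanishes along infinitely many divisors, and is zero. Hence
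$$\mu(v)=\kappa(v)\,dv\quad\text{with }\kappa(v)\in k(Y).$$
If $dv\wedge dv'\ne0$, additivity gives $\kappa(v)=\kappa(v+v')=\kappa(v')$. Given two nonconstant functions on $S$, there is a third one which is independent of each. Thus $\kappa=\kappa(v)$ does not depend on $v$. As $\kappa\,dv$ is closed for two independent functions $v$, one has $\kappa\in k$. Setting $\phi(b)=\ell_0+\kappa$, we obtain
\begin{equation}\label{4.4}
\ell(vb)\equiv v\,\phi(b)\mod k
\end{equation}
for all nonconstant $v$, and by additivity for all $v\in\sO(S)$. The relation \eqref{4.4} determines $\phi(b)$. It follows that $\phi$ is $\sO(S)$-linear and lifts $\ell$. Since $F$ is a functor over $S$, one has $\phi(1)=1$.

We set $w=t^2(\phi(b^2)-\phi(b)^2)$. For $h\in P$, linearity gives
$$\phi\big((h+tb)^2\big)=(h+t\phi(b))^2+w.$$
For general $h$, Lemma \ref{lem:key} provides a nonzero class
$$F\alpha(h+tb)\in H^1\big(Y,\,E(w)\otimes E((h+t\phi(b))^2)\big).$$
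By Corollary \ref{cor:gv} (ii), $H^0(Y,E(w))\ne0$. So $w$ is constant. It vanishes on the zero set of $t$, so $w=0$. Thus $\phi(b^2)=\phi(b)^2$ for all $b$, and $\phi$ is multiplicative by polarization.
\end{proof}

\begin{thm}\label{thm:ret}
Let $X\to S$ and $Y\to S$ be morphisms of smooth connected affine varieties over $k$. Assume that $\dim S\ge3$ and that $Y\to S$ is dominant. For every tensor functor $F:\sC(X)\to\sC(Y)$ over $S$ there is a unique $S$-morphism $u:Y\to X$ such that
\begin{equation}\label{4.5}
F(E(b))\cong E(u^*b)\quad\text{for all } b\in\sO(X).
\end{equation}
The map $F\mapsto u$ is a retraction of \eqref{1.2}, functorial in $X$.
\end{thm}
\begin{proof}
Let $Y^\circ\subset Y$ be a dense affine open subset which is smooth over $S$. Proposition \ref{prop:ring} yields $u:Y^\circ\to X$ satisfying \eqref{4.5} on $Y^\circ$. Then $E(u^*b)$ extends to a connection on $Y$. A pole of $u^*b$ would be an irregular singularity, so $u^*b\in\sO(Y)$. Thus $u$ extends to $Y$. The isomorphisms \eqref{4.5} extend too, as $\sC(Y)\to\sC(Y^\circ)$ is fully faithful.

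If $u'$ is another such morphism, then $u^*b-u'^*b$ is constant for all $b$. Replacing $b$ by $vb$, with $v\in\sO(S)$ nonconstant, we see that this constant is zero. The last assertion follows from the uniqueness.
\end{proof}

Taking $Y=S$, one obtains

\begin{cor}\label{cor:split}
Let $X\to S$ be a morphism of smooth connected affine varieties with $\dim S\ge3$. It has a section if and only if $G(X)\to G(S)$ has a section.
\end{cor}

\section{The section conjecture for towers of curves}

\begin{thm}\label{thm:main}
Under the assumptions of Theorem \ref{thm:ret}, let $X\to S$ be a tower of affine curves. Then there is a unique isomorphism $u^*\cong F$ of tensor functors over $S$. Consequently
$$\Hom_S(Y,X)\to\Hom_{G(S)}(G(Y),G(X))$$
is bijective. In particular, every section of $G(X)\to G(S)$ comes, up to conjugation, from a unique section of $X\to S$.
\end{thm}

The proof occupies this section. Restriction of connections to a dense open subset is fully faithful, so we may assume that $Y\to S$ is smooth. We first strengthen the nonvanishing in Lemma \ref{lem:key}.

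\begin{lem}\label{lem:vis}
Let $z_1,z_2\in\sO(X)$. The pairs $(h_1,h_2)\in P^2$ with
\begin{equation}\label{5.1}
F\big(\alpha(h_1+z_1)\cup\alpha(h_2+z_2)\big)\ne0
\end{equation}
are Zariski dense.
\end{lem}
\begin{proof}
We call $z\in\sO(X)$ {\it visible} if $F\alpha(h+z)\ne0$ for general $h\in P$. Assume first that $z_1$ and $z_2$ are visible. For general $h_\nu$, the space $H^1(Y,E((h_\nu+u^*z_\nu)^2))$ has dimension $1$ by Corollary \ref{cor:gv} (ii). Thus, via \eqref{4.5}, $F\alpha(h_\nu+z_\nu)$ is a nonzero multiple of $\alpha(h_\nu+u^*z_\nu)$. We set
$$a=h_1+ih_2,\qquad v=h_1-ih_2,\qquad z_\pm=u^*(z_1\pm iz_2).$$
By Lemma \ref{lem:basic} (iii), the class in \eqref{5.1} is a nonzero multiple of $\gamma(a+z_+,v+z_-)$. For general $v$, the function $v+z_-$ is a smooth equation on $Y$ with a nonempty zero set. This is Bertini's theorem, as $1\in P$. We fix such a $v$ and apply Corollary \ref{cor:gv} (i) to $U=E(z_+(v+z_-))$. It shows that $\gamma(a+z_+,v+z_-)=\gy(1)\ne0$ for general $a$. So for each general $v$, \eqref{5.1} holds for general $a$. This proves the lemma for visible $z_1,z_2$.

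Set $H_\nu=h_\nu+z_\nu$. Both $H_1^2+H_2^2$ and $dH_1\wedge dH_2$ are invariant under rotations. Hence
$$\alpha(H_1)\cup\alpha(H_2)=\alpha\Big(\frac{H_1+H_2}{\sqrt2}\Big)\cup\alpha\Big(\frac{H_2-H_1}{\sqrt2}\Big).$$
So \eqref{5.1} implies $F\alpha((H_1+H_2)/\sqrt2)\ne0$. For fixed $v$, the map $a\mapsto(h_1+h_2)/\sqrt2$ is an affine automorphism of $P$. Therefore $(z_1+z_2)/\sqrt2$ is visible.

For any $z$, the functions $\sqrt2\,tz$ and $\sqrt2\,(1-t)z$ are visible by Lemma \ref{lem:key}. So every function is visible, and the lemma follows.
\end{proof}

We argue by induction on the length of the tower, the case $X=S$ being trivial. We write $X\xrightarrow{f}B\to S$, with $f$ an affine curve, and set $u_B=fu$. This is the morphism attached to $Ff^*$. By induction there is a unique isomorphism $u_B^*\cong Ff^*$ over $S$, and we use it to identify those two functors. For $g\in\sO(X)$ we write $V(g)=V\otimes E(g)$. If $V(g)$ is good and $W\in\sC(Y)$, we define
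\begin{gather}\label{5.2}
\Theta_{V,W}:\Hom(u^*V,W)\to\Ext^1\big(u_B^*M(V(g)),\,W\otimes E(u^*g)\big),\\
\psi\mapsto(\psi\otimes1)\circ u^*\xi(V(g)).\notag
\end{gather}

\begin{prop}\label{prop:theta}
Given finitely many pairs $(V,W)$, with $V\in\sC(X)$ and $W\in\sC(Y)$, there is a $g\in\sO(X)$ with the following properties.
\begin{itemize}
\item[(i)] $E(g)$ and all the $V(g)$ are good.
\item[(ii)] All the maps $\Theta_{V,W}$ are bijective.
\item[(iii)] $F\xi(E(g))\ne0$.
\end{itemize}
\end{prop}
\begin{proof}
The projection $f':X'=X\times_BY\to Y$ is an affine curve, and $X'$ is smooth over $S$. The graph $\Sigma\subset X'$ of $u$ is a section of $f'$. Let $R\subset\sO(X)$ be a finite dimensional subspace which generates the algebra, and let $x$ be as in Definition \ref{defn:curve}. We set $z_1=x^N$. We take $N$ so large that $z_1$ has a pole of higher order than all elements of $R$, and that this order exceeds the bounds of Lemma \ref{lem:good} for the connections $V$ and their pull-backs to $X'$.

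For $z_2\in R$, we consider the functions $w_\nu=z_\nu-u^*z_\nu$ on $X'$, $\nu=1,2$. They vanish on $\Sigma$, and $w_1\ne0$. Since $R$ separates the points of $X$, we can choose $z_2$ such that $w_2$ vanishes identically on no component of $\{w_1=0\}$ other than $\Sigma$. Then the set $T=\{w_1=w_2=0\}$ has codimension $\ge2$ outside $\Sigma$. For $h_1,h_2\in P$ we set
$$g=(h_1+z_1)^2+(h_2+z_2)^2.$$
It has a pole of exact order $2Ne$. So (i) holds, on $X$ and on $X'$.

On $X'$ one has
$$u^*g-g=g_0-2h_1w_1-2h_2w_2,$$
where $g_0$ does not depend on $h_1,h_2$. By base change and Proposition \ref{prop:xi} (ii), $\Theta_{V,W}$ is the Gysin map $H^0(\Sigma,U)\to H^2(X',U)$ for
$$U=V^\vee\otimes f'^*W\otimes E(g_0)\otimes E(-2h_1w_1-2h_2w_2).$$
For general $(h_1,h_2)$, Proposition \ref{prop:gv} gives $H^j(X'\setminus T,U)=0$ for $j\le2$. Cohomology with supports in codimension $\ge2$ vanishes in degrees $\le3$. So $H^j(X'\setminus\Sigma,U)=0$ for $j\le2$, and (ii) follows from \eqref{2.3}.

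By Lemma \ref{lem:vis} we can choose $(h_1,h_2)$ such that \eqref{5.1} holds as well. By Proposition \ref{prop:xi} (i), the class $\alpha(h_1+z_1)\cup\alpha(h_2+z_2)$ equals $\xi(E(g))\circ f^*\beta$ for some $\beta$. Its image under $F$ is nonzero. This shows (iii).
\end{proof}

Let $F'$ be either $F$, or the functor $V\mapsto u^*V\otimes W$ for some $W\in\sC(Y)$. One has $F'(V\otimes f^*N)=F'(V)\otimes u_B^*N$ for $N\in\sC(B)$. We call a natural transformation $\eta$ between two such functors {\it $B$-linear} if $\eta_{V\otimes f^*N}=\eta_V\otimes1$ for all $V$ and $N$.

\begin{lem}\label{lem:unique}
Let $\eta_V:u^*V\to u^*V\otimes W$ be a $B$-linear natural transformation. If $\eta_\sO=0$, then $\eta=0$.
\end{lem}
\begin{proof}
By linearity, $\eta_{f^*N}=0$ for all $N$. Both functors are exact, so for $\epsilon\in\Ext^1(V'',V')$ naturality gives
\begin{equation}\label{5.3}
\eta_{V'}\circ u^*\epsilon=(u^*\epsilon\otimes1_W)\circ\eta_{V''}.
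\end{equation}
We fix $V$ and set $W'=\sEnd(u^*V)\otimes W$. We choose $g$ as in Proposition \ref{prop:theta} for the pairs $(V,u^*V\otimes W)$ and $(\sO,W')$.

For $\epsilon=\xi(V(g))$ the right side of \eqref{5.3} vanishes. As $\Theta_{V,u^*V\otimes W}$ is injective, we get $\eta_{V(g)}=0$. Now we take
$$\epsilon=1_V\otimes\xi(E(g))\in\Ext^1\big(V\otimes f^*M(E(g)),\,V(g)\big).$$
This time the left side of \eqref{5.3} vanishes. The right side is $\eta_V\otimes u^*\xi(E(g))$. This is $\Theta_{\sO,W'}(\eta_V)$, where $\eta_V$ is viewed as a flat section of $W'$. Thus $\eta_V=0$.
\end{proof}

\begin{lem}\label{lem:exist}
There is a $B$-linear natural transformation $\eta:u^*\to F$ with $\eta_\sO=1$.
\end{lem}
\begin{proof}
The category $\sC(X)$ is essentially small, and the spaces $\Hom(u^*V,FV)$ are finite dimensional. The conditions on $\eta$ form a system of inhomogeneous linear equations over $k$, each in finitely many unknowns. Such a system has a solution if every finite subsystem has one. So it suffices to construct $\eta_V$ for $V$ in a finite set $\sV$ of objects containing $\sO$, subject to the equations which involve only those objects.

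We choose $g$ as in Proposition \ref{prop:theta} for all pairs $(V,FV')$ with $V,V'\in\sV$. We also choose an isomorphism $F(E(g))\cong E(u^*g)$. Then $F\xi(V(g))$ lies in the target of $\Theta_{V,FV}$. So there is a unique $\eta_V:u^*V\to FV$ with
\begin{equation}\label{5.4}
\Theta_{V,FV}(\eta_V)=F\xi(V(g)).
\end{equation}

Let $\mu:V\to V'$ be a morphism between objects of $\sV$, and let $M(\mu):M(V(g))\to M(V'(g))$ be the induced map. By functoriality of $\xi$, the map $\Theta_{V,FV'}$ sends both $F\mu\circ\eta_V$ and $\eta_{V'}\circ u^*\mu$ to $F\xi(V'(g))\circ u_B^*M(\mu)$. So they are equal. If $V$ and $V\otimes f^*N$ lie in $\sV$, then by \eqref{3.1} the map $\eta_V\otimes1$ satisfies \eqref{5.4} for $V\otimes f^*N$. So it equals $\eta_{V\otimes f^*N}$. Finally $\eta_\sO$ is a scalar, which is nonzero by Proposition \ref{prop:theta} (iii). We divide by it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
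Let $\eta$ be as in Lemma \ref{lem:exist}, and let $\eta'_V:FV\to u^*V$ be the transpose of $\eta_{V^\vee}$. Then $\eta'$ is natural and $B$-linear, and $\eta'_\sO=1$. Lemma \ref{lem:unique} gives $\eta'\eta-1=0$. As $u^*V$ and $FV$ have the same rank, $\eta$ is an isomorphism.

We fix $V'\in\sC(X)$. The endomorphisms
$$\eta_{V\otimes V'}^{-1}\circ(\eta_V\otimes\eta_{V'})-1\quad\text{of}\quad u^*V\otimes u^*V'$$
define a $B$-linear natural transformation $u^*V\to u^*V\otimes\sEnd(u^*V')$ in the variable $V$. It vanishes for $V=\sO$, so it is zero by Lemma \ref{lem:unique}. Thus $\eta$ is a tensor isomorphism. It extends $u_B^*\cong Ff^*$, so it is an isomorphism over $S$.

Any other tensor isomorphism over $S$ has the same restriction to $\sC(B)$, by induction. It is therefore $B$-linear, and equals $\eta$ by Lemma \ref{lem:unique}. This completes the induction and shows that \eqref{1.2} is surjective. It is injective by Theorem \ref{thm:ret}.
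\end{proof}

\section{The generic fiber and the dimension of the base}

Let $X\to S$ be a tower of affine curves, and let $K=k(S)$. Every smooth, geometrically connected affine curve over a function field is such a generic fiber $X_K$. The categories $\sC(X_K/k)$ and $\sC(K/k)$ of \cite{EH} are the unions of the full subcategories $\sC(X\times_SS')$ and $\sC(S')$, where $S'$ runs through the dense affine open subsets of $S$. By a section of \eqref{1.1} we mean a tensor functor $\sC(X_K/k)\to\sC(K/k)$ over $\sC(K/k)$. We say that it has {\it good reduction} if it maps $\sC(X\times_SS')$ to $\sC(S')$ for all sufficiently small $S'$.

\begin{cor}
If $\dim S\ge3$, then $X_K(K)$ is in bijection with the set of isomorphism classes of sections of \eqref{1.1} with good reduction.
\end{cor}
\begin{proof}
A rational point extends over all small $S'$, so its section has good reduction. Conversely, let $F$ have good reduction. For each small $S'$, Theorem \ref{thm:main} gives $u\in X(S')$ and an isomorphism $u^*\cong F$ on $\sC(X\times_SS')$. Both are unique, so they are compatible with shrinking $S'$.
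\end{proof}

\begin{prop}
Theorems \ref{thm:ret} and \ref{thm:main} fail for $Y=S=\A^1$ and $X=\A^2$.
\end{prop}
\begin{proof}
Let $t$ be the coordinate of $S$, and let $H$ be a linear algebraic group. A homomorphism $G(S)\to H$ is an $H$-torsor with a connection on $\A^1$, trivialized at the base point. The torsor is trivial, since $\A^1$ is simply connected and affine and by \cite{RR}. So the connection is $d+\theta\,dt$ with $\theta\in{\rm Lie}(H)[t]$. Hence the homomorphism lifts along any surjection $H'\to H$ of linear algebraic groups.

It follows that any surjection $\tilde G\to G(S)$ of affine group schemes splits. Indeed, consider the pairs consisting of a normal subgroup $N$ of $\tilde G$ in the kernel, and a section of $\tilde G/N\to G(S)$. By Zorn's lemma there is a minimal pair. If $N\ne1$, we choose an algebraic quotient $H'=\tilde G/N'$ with $N\not\subset N'$, and set $H=\tilde G/NN'$. Then $\tilde G/(N\cap N')=\tilde G/N\times_HH'$, and the section lifts to this group. This is a contradiction.

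Let $y$ be the second coordinate of $X$. The connections $E(y)$ and $E(y^2)$ define a homomorphism $G(X)\to G(S)\times\G_m^2$. It is surjective, because $X\to S$ has a section and the group of a fiber maps onto $1\times\G_m^2$. So every section of $G(S)\times\G_m^2\to G(S)$ lifts to $G(X)$. In particular there is an $F$ over $S$ with $F(E(y))\cong\sO$ and $F(E(y^2))\cong E(t)$. If \eqref{4.5} held, $u^*y$ would be constant and its square would not.
\end{proof}

\begin{rmk}
For $\dim S=2$ the argument of Lemma \ref{lem:key} breaks down, because the class $\alpha(h)\cup\gamma(a,v)$ in \eqref{4.2} comes from $H^3$ of an affine surface and vanishes. We do not know whether the theorems hold in this case.
\end{rmk}

\appendix
\section{Holonomic complexes}

We fix here the conventions used in Section 3, and prove Proposition \ref{prop:gv}. The facts on $\sD$-modules can be found in \cite[Chapters 1 and 3]{HTT}.

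\subsection{The operations}
On a smooth scheme $Z$ we work in the bounded derived category of holonomic $\sD_Z$-modules. We identify a connection $V$ with the corresponding module placed in cohomological degree $\dim Z$, and count shifts from there. Then $\Hom(V,W[j])=H^j(Z,V^\vee\otimes W)$. For a morphism $f$ one has the adjoint pairs $(f^*,f_*)$ and $(f_!,f^!)$, which are exchanged by duality. There is a map $f_!\to f_*$, which is an isomorphism for proper $f$. The functor $f_!$ commutes with base change. On connections, $f^*$ is the usual pull-back. If $f$ is smooth of relative dimension $d$, then $f^!=f^*[2d]$, and $f_*$ is computed by the relative de Rham complex.

\subsection{Proof of Proposition \ref{prop:gv}}
Let $r:Z\to S$ be the given morphism, and $d$ its relative dimension. We cover $Z\setminus T$ by finitely many affine open sets, on each of which some $w_\nu$ is invertible and there is an \'etale morphism $(r,c)$ to $S\times\A^d$. Their intersections have the same properties. By the \v{C}ech spectral sequence, it suffices to prove the vanishing on one such open set $Z_0$.

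Let $\Lambda$ be the dual vector space of $P^m$. We define
$$\psi:Z_0\to\Lambda,\qquad \psi(z)(a_1,\dots,a_m)=\sum_\nu a_\nu(r(z))\,w_\nu(z).$$
If $w_\nu$ is invertible, then each function $a\circ r=(aw_\nu)/w_\nu$, $a\in P$, is a quotient of two coordinates of $\psi$. As $P$ generates $\sO(S)$, a tangent vector killed by $d\psi$ is killed by $dr$. So the affine morphism $(\psi,c):Z_0\to\Lambda\times\A^d$ is unramified. Locally it is a closed immersion followed by an \'etale morphism, and its direct image is exact on $\sD$-modules. The projection to $\Lambda$ lowers cohomological degrees by at most $d$. Since $U$ lies in degree $n+d$, the complex $\psi_*U$ has its cohomology modules in degrees $\ge n$. They are holonomic.

An element $a\in P^m$ is a linear function on $\Lambda$, and by the projection formula we have to compute $H^j(\Lambda,\psi_*U\otimes E(a))$. Let $N$ be a holonomic module on $\Lambda$, placed in degree $0$. The de Rham complex of $N\otimes E(a)$ is the Koszul complex of the operators $\partial_l+a_l$ on $\Gamma(\Lambda,N)$, in degrees $\le0$, where the $a_l$ are the coordinates of $a$. This is the derived fiber of the Fourier transform of $N$ at the point $\pm a$. The Fourier transform is holonomic, so it is a vector bundle on a dense open subset. Thus for general $a$ the complex has cohomology only in degree $0$. We apply this to the finitely many cohomology modules of $\psi_*U$, and obtain the vanishing for $j<n$. \hfill$\Box$

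\end{document}
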